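\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\oc}{\mathcal{O}}
\newcommand{\xc}{\mathcal{X}}
\newcommand{\yc}{\mathcal{Y}}
\newcommand{\lc}{\mathcal{L}}
\newcommand{\mc}{\mathcal{M}}
\newcommand{\nc}{\mathcal{N}}
\newcommand{\fc}{\mathcal{F}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Factoriality and N\'eron-Severi groups over the integers]
{Factoriality and N\'eron-Severi groups of a surface in $\Ps^3$ over the integers}
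\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f\in\bZ[x_0,\dots,x_3]$ be a form of degree $d\geq 4$ defining a smooth surface $X\subset\Ps^3$, and let $\|f\|$ be the largest absolute value of its coefficients. The discriminant of $f$ is at most a constant times $\|f\|^D$, where $D=4(d-1)^3$. We prove that if the product of the primes dividing the discriminant exactly once exceeds $c(d)\|f\|^{D-2/d}$, then every complex curve on $X$ is a complete intersection. So a large squarefree discriminant forces the conclusion of the Noether-Lefschetz Theorem. This follows from a Grothendieck-Lefschetz Theorem for the arithmetic threefold $f=0$ in $\Ps^3_{\bZ}$: a divisor which is not a complete intersection can exist only if the singularities of the threefold, including a contribution from infinity, are large compared with the height of $f$. The estimate is uniform in the divisor and in the number field, and its leading coefficient is optimal up to a factor $4/3$. We also deduce that $\bZ[x_0,\dots,x_3]/(f)$ is a unique factorization domain when the threefold has integral fibres and few ordinary singular points, and $f$ is not too close to a singular complex form.
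\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\bZ[x_0,\dots,x_3]$ be a primitive form of degree $d$ defining a smooth surface $X\subset\Ps^3_{\bQ}$. The same equation defines a three-dimensional scheme $\xc\subset\Ps^3_{\bZ}$, which we call {\it factorial} when $\bZ[x_0,\dots,x_3]/(f)$ is a unique factorization domain. By Nagata's criterion,
\begin{equation}\label{fact}
\begin{gathered}
\text{$\xc$ is factorial if and only if $f$ is irreducible modulo every prime}\\
\text{and $\Pic(X)$ is generated by $\oc_X(1)$.}
\end{gathered}
\end{equation}
The Picard group of $X$ coincides with its N\'eron-Severi group. It is torsion free, and $\oc_X(1)$ is not divisible in it, even over $\bC$ (\cite{SGA7}, Exp. XI). So the last condition only says that $\Pic(X)$ has rank one.

For a complex complete intersection threefold, a divisor which is not a complete intersection forces singular points. There must be at least one, by the Grothendieck-Lefschetz Theorem. On a nodal hypersurface of degree $d$ in $\Ps^4$ there must be at least $(d-1)^2$ \cite{Cheltsov}, and bounds are known also for ordinary points of higher multiplicity \cite{PRS}. For arbitrary isolated singularities, Di Gennaro and Franco \cite{DF} translate the factoriality of a complete intersection in $\Ps^5$ into a Noether-Lefschetz property of a smooth fourfold containing it.

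Over $\bZ$ even the first of these statements fails: the quadric $x_0x_1=x_2x_3$ is smooth over $\bZ$ and is not factorial. The reason is that $\Spec\bZ$ is not complete, so that one needs a hypothesis at infinity. With hypotheses of this kind, Bost proved Lefschetz Theorems for the fundamental group of an arithmetic surface \cite{Bost}, and Charles proved an arithmetic Bertini irreducibility theorem \cite{Charles}. We know of no published counterpart for the divisors of an arithmetic threefold.

The question is tied to the arithmetic of the Noether-Lefschetz Theorem. For $d\geq4$, the complex surfaces of Picard number $>1$ form a countable union of proper subvarieties, which is dense \cite{CHM}. There are surfaces over number fields outside this union \cite{Terasoma}, \cite{Andre}, \cite{MP} (see \cite{BBU} for recent progress), and a pencil with large monodromy meets it in finitely many rational points \cite{CT}. These theorems do not say which surfaces are the exceptions. Particular surfaces have been treated by means of their automorphisms \cite{Shioda}, or by studying their reductions at one or two good primes \cite{vL}, \cite{EJ}.

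In this paper we show that the principle recalled above does hold over $\bZ$, once the archimedean place is counted among the singularities. As a result, {\it a surface of degree at least four whose discriminant is large and squarefree has Picard number one over $\bC$}.

We need some notation. For a place $v$ of a number field $K$, let $|\cdot|_v$ be the absolute value extending a standard one of $\bQ$, and put $n_v=[K_v:\bQ_v]/[K:\bQ]$. Denote by $\|\cdot\|_v$ the largest absolute value of the coordinates of a vector, or of the coefficients of a form. If $f\in K[x_0,\dots,x_3]$ defines a smooth surface $X$ of degree $d$, its {\it height} and its {\it condition number} at $v$ are
$$
h(f)=\sum_v n_v\log\|f\|_v,\qquad
\mu_v(f)=\max\left\{1,\ \sup_{x\in X(\overline K_v)}\frac{\|f\|_v\,\|x\|_v^{d-1}}{\|\nabla f(x)\|_v}\right\}.
$$
The condition number is large when $X$ is close to being singular. For $v$ finite, let $\oc_v$ be the localization of $\oc_K$ at $v$, and let $\xc_v$ be the closure of $X$ in $\Ps^3_{\oc_v}$. One has $\mu_v(f)=1$ exactly when $\xc_v$ is smooth. Our basic result is the following inequality.

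\medskip
\begin{theorem}\label{main}
For every $d\geq2$ there is a constant $c(d)$ with the following property. Let $X\subset\Ps^3_K$ be a smooth surface of degree $d$ over a number field, with equation $f$, and let $L$ be a line bundle on $X$ which is not a power of $\oc_X(1)$. Let $S$ be a finite set of places containing the archimedean ones. For $v\notin S$ let $r_v\in\oc_v$ be a nonzero element, which is a unit for almost all $v$. Assume that, for every $v\notin S$, some positive power of $L$ extends to a line bundle on the blowing-up of $\xc_v$ along an ideal sheaf containing $r_v$. Then
$$
h(f)\leq d\left(\sum_{v\in S}n_v\log\mu_v(f)+\sum_{v\notin S}n_v\log\frac1{|r_v|_v}\right)+c(d).
$$
\end{theorem}
\medskip

If a power of $L$ extends to $\xc_v$ itself, for instance if $\xc_v$ is regular, one takes $r_v=1$. Then $v$ contributes nothing, however singular the fibre over $v$ may be. The constant depends neither on $K$ nor on $L$, and so the inequality holds on all the components of the Noether-Lefschetz locus at once. The archimedean terms cannot be omitted, and the coefficient $d$ cannot be replaced by any number smaller than $3d/4$ (Remark \ref{sharp}). For $K=\bQ$ we obtain the Grothendieck-Lefschetz Theorem, and a criterion for factoriality in the presence of few singular points.

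\medskip
\begin{corollary}\label{coro}
For every $d\geq2$ there is a constant $c(d)$ with the following property. Let $f\in\bZ[x_0,\dots,x_3]$ be a primitive form of degree $d$ defining a smooth surface $X$, and put $\|f\|=\|f\|_\infty$ and $\mu=\mu_\infty(f)$.

{\rm(i)} If $\|f\|>c(d)\mu^d$, then every line bundle on $\xc$ restricts to a power of $\oc_X(1)$.

{\rm(ii)} Assume that $\xc$ has finitely many non-regular points, and that its blowing-up at these points is regular, as happens for ordinary multiple points. Let $N$ be the product of the primes over which they lie. If $\|f\|>c(d)(N\mu)^d$, then $\Pic(X)$ is generated by $\oc_X(1)$. If moreover $f$ is irreducible modulo the primes dividing $N$, then $\xc$ is factorial.
\end{corollary}
\medskip

The number $\mu$ is bounded on every closed cone of real forms containing no nonzero singular form. Hence the hypothesis of (i) holds for a set of forms of density one.

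Corollary \ref{coro} concerns divisors defined over $\bQ$. In order to reach all complex curves one has to extend the ground field, and this destroys regularity. When $d\geq4$ the difficulty can be overcome at the primes which divide the discriminant only once. Recall that the discriminant $\Delta(f)$ is an irreducible polynomial over $\bZ$ in the coefficients of $f$, homogeneous of degree
$$
D=4(d-1)^3.
$$
Let $v$ be a finite place, with residue field $k_v$ of characteristic $p$ and with absolute ramification index $e_v$. We say that $v$ is {\it simple} for $f$ if $2e_v<p-1$ and if $\Delta(f)$ is a uniformizer at $v$ once $f$ is scaled so that $\|f\|_v=1$.

\medskip
\begin{theorem}[Arithmetic Noether-Lefschetz Theorem]\label{NL}
For every $d\geq4$ there is a constant $c(d)$ with the following properties.

{\rm(i)} Let $f$ be a form of degree $d$ over a number field $K$, defining a smooth surface $X$. If
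\begin{equation}\label{hyp}
\frac1{[K:\bQ]}\sum_{v\ \mathrm{simple}}\log\#k_v>\left(D-\frac2d\right)h(f)+c(d),
\end{equation}
then $\Pic(X_{\bC})$ is generated by $\oc_X(1)$.

{\rm(ii)} In particular, let $f\in\bZ[x_0,\dots,x_3]$ have degree $d$ and $\Delta(f)\neq0$. If the product of the primes dividing $\Delta(f)$ exactly once is greater than $c(d)\|f\|^{D-2/d}$, then $\Pic(X_{\bC})$ is generated by $\oc_X(1)$.
\end{theorem}
\medskip

In other words, at every rational point of the Noether-Lefschetz locus the discriminant is either unusually small or divisible by a large square. The simplest case reads as follows.

\medskip
\begin{corollary}\label{cone}
Let $d\geq4$, and let $\Omega$ be a closed cone of real forms of degree $d$ on which $\Delta$ vanishes only at the origin. With finitely many exceptions, for every integral form $f\in\Omega$ with squarefree discriminant both $\bZ[x_0,\dots,x_3]/(f)$ and $\bC[x_0,\dots,x_3]/(f)$ are unique factorization domains.
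\end{corollary}
\medskip

In every degree, hypothesis (\ref{hyp}) is satisfied by forms of arbitrarily large height over number fields of degree $<D$ (Corollary \ref{examples}). Over $\bQ$, the $abc$ conjecture gives infinitely many such forms in every pencil transversal to the discriminant, by Granville's theorem on squarefree values of binary forms \cite{Granville}. We have no unconditional construction over $\bQ$ for large $d$. Nor do we know the best exponent in place of $2/d$. For comparison, the discriminant of the surfaces containing a fixed line has a square factor of degree $4(d-1)$ in the coefficients.

Here is the idea of the proof of Theorem \ref{main}. As in \cite{DF}, Section 2, we play a double point computation against the Hodge Index Theorem, though on a different variety. Project $X$ onto a plane from a point $P$, and let $Y$ be the surface of pairs of points of $X$ with the same image. The difference $M$ of the two pull-backs of $L$ is trivial on the curve where the two points come together, and this curve is a hyperplane section of $Y$. So an arithmetic self-intersection number of $M$ becomes a sum of local terms. Each prime modulo which $P$ falls on $X$ gives a positive term, and by the product formula these terms add up to a multiple of $h(f)$. On the other hand the total is not positive, by the arithmetic Hodge Index Theorem \cite{Moriwaki}, \cite{YZ}. Therefore the bad places and the archimedean places must compensate. We bound their terms by finding a tube around the diagonal on which $M$ carries no curvature, or at infinity only a bounded amount. Measuring positivity by the size of such neighbourhoods is in the spirit of \cite{Bost}.

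To deduce Theorem \ref{NL} we prove that at a simple place all line bundles extend, over any extension of $K$ (Proposition \ref{node}). Otherwise a multiple of the exceptional curve over the node of the special fibre would lift to characteristic zero as a divisor class. An argument of Raynaud \cite{Raynaud}, used for K3 surfaces in \cite{EJ}, shows that the class of the curve itself would lift, and this contradicts the Riemann-Roch Theorem.

\section{Proof of Theorem \ref{main} and consequences}

In the proofs, $c$ denotes a positive constant depending only on $d$, whose value may change from line to line.

\begin{proof}[Proof of Theorem \ref{main}]
The hypotheses and both sides of the inequality are preserved by finite extensions of $K$. So we may assume that $K$ is totally imaginary and that the coefficients of $f$ generate the unit ideal of $\oc_K$. For the same reason we may choose, for the finite places $v\in S$, nonzero elements $r_v\in\oc_v$ such that
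\begin{equation}\label{rv}
|r_v|_v\leq\mu_v(f)^{-1},\qquad
\sum_{v\in S,\ v\nmid\infty}n_v\log\frac1{|r_v|_v\,\mu_v(f)}\leq1 .
\end{equation}
Let $\Sigma$ be the set of finite places $v$ such that $v\in S$, or $r_v$ is not a unit, or $\xc_v$ is not smooth. It is a finite set. Replacing $L$ by a positive power, twisted by a power of $\oc_X(1)$, we may assume that $L$ itself extends to the given blowing-up for all $v\in\Sigma-S$, and that $L\cdot\oc_X(1)=0$. The new $L$ is not numerically trivial, and so
$$
q:=-L^2>0.
$$

We begin by choosing the centre of projection.

\begin{lemma}\label{centre}
After a finite extension of $K$, there is a change of coordinates in $GL_4(\oc_K)$, bounded by $c$ together with its inverse at all archimedean places, with the following property. In the new coordinates $(y,z)=(y_1,y_2,y_3,z)$, the coefficient $a$ of $z^d$ in $f$ satisfies
$$
|a|_v=1\quad\text{for } v\in\Sigma,\qquad |a|_v\geq\|f\|_v/c\quad\text{for } v\mid\infty .
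$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{centre}]
The polynomial $g(T)=f(T,T^{d+1},T^{(d+1)^2},1)$ has the same coefficients as $f$, and degree at most $k=d(d+1)^2$. For $v\mid\infty$, one of the $k+1$ numbers $2,4,\dots,2k+2$, say $\rho_v$, is at distance at least $1$ from the moduli of all the roots of $g$. If $|t|_v$ is within $1/2$ of $\rho_v$, then $|t-\alpha|_v\geq\max\{1,|\alpha|_v\}/c$ for every root $\alpha$, and therefore $|g(t)|_v\geq\|f\|_v/c$.

We may assume that the residue fields at $\Sigma$ have more than two elements. Take $n$ such that, for all $v\in\Sigma$, the nonzero roots of the reduction of $g$ are $n$-th roots of unity. The elements of $\oc_K$ with prescribed residues at $\Sigma$ form a translate of a lattice in $K\otimes\bR$. Hence there is $\beta\in\oc_K$ whose residues at $\Sigma$ are different from $0$ and $1$, and whose distance from the point $(\rho_v^{\,n})_{v\mid\infty}$ is bounded independently of $n$. Replace $n$ by a large multiple and put $t=\beta^{1/n}$. Then $g(t)$ is a unit at all places over $\Sigma$, and the modulus of $t$ at any place over $v\mid\infty$ is within $1/2$ of $\rho_v$. So we may take
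$$
y_1=x_0-tx_3,\quad y_2=x_1-t^{d+1}x_3,\quad y_3=x_2-t^{(d+1)^2}x_3,\quad z=x_3,
$$
for which $a=g(t)$.
\end{proof}

This change of coordinates modifies $h(f)$ and the archimedean numbers $\log\mu_v(f)$ by at most $c$, and has no effect at the finite places. By the product formula we now have
\begin{equation}\label{gain}
\sum_{v\notin\Sigma,\ v\nmid\infty}n_v\log\frac1{|a|_v}=\sum_{v\mid\infty}n_v\log|a|_v\geq h(f)-c .
\end{equation}

Let $\pi:X\to\Ps^2$, $(y,z)\mapsto y$, be the projection from $P=(0,0,0,1)$. It is finite and flat of degree $d$. The fibre product $X\times_{\Ps^2}X$ is the union of the diagonal and of the reduced surface
$$
R=\left\{(y,z_1,z_2)\ :\ f(y,z_1)=0,\quad\frac{f(y,z_1)-f(y,z_2)}{z_1-z_2}=0\right\},
$$
which is finite and flat of degree $d-1$ over each factor. Let $Y$ be a desingularization of $R$. It may be disconnected, and we may assume that its components are geometrically connected. Denote by $p_1,p_2:Y\to X$ the projections, and put
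$$
A=p_1^*\oc_X(1)=p_2^*\oc_X(1),\qquad s=z_1-z_2\in H^0(Y,A),\qquad M=p_1^*L\otimes p_2^*L^{-1}.
$$
On each component of $Y$ the bundle $A$ is nef and big, the section $s$ is nonzero, and $M\cdot A=0$. On $\dv(s)$ one has $p_1=p_2$, so that $M$ has there a canonical trivializing section, which we call $1$.

The correspondence $R$ acts on divisors as $\pi^*\pi_*-\mathrm{id}$, and $\pi_*c_1(L)$ has degree zero. Hence $p_1^*L\cdot p_2^*L=q$, and
\begin{equation}\label{square}
M^2=-2(d-1)q-2q=-2dq .
\end{equation}

We are going to put adelic metrics on $M$ and $A$, and we recall the two facts about them which we need. The first is the arithmetic Hodge Index Theorem (\cite{YZ}, Theorem 1.3 of the arXiv version). Let $\overline M$ be an integrable and $\overline A$ a nef adelic line bundle on a normal, geometrically connected projective surface over $K$, with $A$ big and $M\cdot A=0$. Then
\begin{equation}\label{hodge}
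\overline M^2\cdot\overline A\leq0 .
\end{equation}
We apply this to each component of $Y$ and add the results. The second fact is the formula computing this number, divided by $[K:\bQ]$, by means of a section (see \cite{CLT}):
\begin{equation}\label{induction}
\overline M^2\cdot\overline A=\bigl(\overline M|_{\dv(s)}\bigr)^2-\sum_vn_v\int\log\|s\|_{\overline A,v}\;c_1(\overline M)_v^2 .
\end{equation}
For $v\mid\infty$ the integral is the usual one over $Y(\bC)$. For $v$ finite our metric on $M$ will be given by a line bundle $\mc$ on a normal projective flat model $\yc$ of $Y$ over $\oc_v$. Each component $Z$ of the special fibre of $\yc$, of multiplicity $m_Z$, defines an absolute value $|\cdot|_Z$ extending $|\cdot|_v$ on the function field of a component of $Y$. The signed measure $c_1(\overline M)_v^2$ gives this absolute value the mass $m_Z(\mc^2\cdot Z)$. At every place the total mass is $M^2$.

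At each place we consider the function
$$
\tau=|s|/\|y\|,
$$
which measures how far apart the two points are. The next three lemmas define the metrics of $M$.

\begin{lemma}\label{bad}
Let $v\in\Sigma$. There is a model $(\yc,\mc)$ of $(Y,M)$ over $\oc_v$ for which the section $1$ has norm one along $\dv(s)$, and such that $\mc$ is trivial on every component $Z$ of the special fibre with $\tau(Z)<|r_v|_v$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bad}]
Put $r=r_v$. Since $a$ is a unit, one has $|z|\leq\|y\|$ at all points of $X$ over valued extensions of $K_v$. Hence, in a chart $y_i=1$ with $|y_i|=\|y\|$, the two points $x=(y,z_1)$ and $x'=(y,z_2)$ have integral coordinates, and $\tau=\|x-x'\|$.

First assume $v\notin S$. Let $\xc'$ be the given blowing-up of $\xc_v$, and $\lc$ the extension of $L$. Take a normal model $\yc$ mapping to $\xc'\times_{\oc_v}\xc'$, and put $\mc=p_1^*\lc\otimes p_2^*\lc^{-1}$. Clearly $1$ has norm one. Let $g_0=r,g_1,\dots,g_k$ generate the ideal in our chart. If $\|x-x'\|_Z<|r|$, then
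$$
|g_i(x)-g_i(x')|_Z<|r|\leq\max_j|g_j(x)|_Z\qquad\text{for all } i.
$$
So $x$ and $x'$ have the same reduction in $\xc'$. Thus $Z$ maps to the diagonal, where $\mc$ is trivial.

Now assume $v\in S$. Let $B$ be the normalized blowing-up of $\xc_v$ along the ideal of the partial derivatives of $f$. Its generic fibre is $X$. Let $W$ be the blowing-up of $B\times_{\oc_v}\xc_v$ along the ideal generated by $r$ and by the ideal of the graph of $B\to\xc_v$. The generic fibre of $W$ is $X\times X$, and the graph lifts to a section $\sigma:B\to W$. We claim that
\begin{equation}\label{smooth}
W\to B\ \text{ is smooth along }\sigma(B).
\end{equation}
We work in an affine chart of $\Ps^3$. By Euler's relation, the three affine derivatives generate the ideal which we have blown up. So, locally on $B$, we may write $\nabla f(x)=j\,u$, where $j$ is a function and $u$ a unimodular vector. By (\ref{rv}), $r/j$ has absolute value at most one at all the points reducing to this open set. Since $B$ is normal, $r/j$ is regular there. Near $\sigma(B)$, the scheme $W$ is the closure of its generic fibre in $B\times\mathbb A^3$, with coordinates $w=(x'-x)/r$. By Taylor's formula
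$$
f(x+rw)=rj\left(u\cdot w+\frac rj\,Q(w)\right),
$$
where $Q$ has regular coefficients and vanishes to order two at $w=0$. The expression in brackets defines a scheme which is smooth over $B$ along $w=0$. Being flat over $\oc_v$ there, this scheme coincides with $W$ near $\sigma(B)$. This proves (\ref{smooth}).

Let $U\subset W$ be the smooth locus of $W\to B$. It contains $\sigma(B)$ and the generic fibre. Extend $p_2^*L$ to a coherent sheaf $\fc$ on $U$. By the flattening theorem (\cite{RG}, I, Th\'eor\`eme 5.2.2), there is a blowing-up of $B$, with centre in the special fibre, over which the strict transform of $\fc$ is flat. Replace $B$ by this blowing-up, $U$ and $\sigma$ by their base changes, and $W$ and $\fc$ by their strict transforms. A coherent sheaf on a smooth $B$-scheme which is flat over $B$ is a perfect complex. So $\fc$ has a determinant $\nc$ \cite{KM}, which is a line bundle on $U$ extending $p_2^*L$.

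Let $\mc$ be the tensor product of $\nc^{-1}$ with the pull-back of $\sigma^*\nc$ to $U$. It extends $p_1^*L\otimes p_2^*L^{-1}$, and $1$ extends to a trivialization of $\mc$ along $\sigma(B)$. After a blowing-up of $W$ with centre outside $U$, $\mc$ extends to a line bundle on $W$. Take a normal model $\yc$ mapping to $W$, and pull $\mc$ back. If $\tau(Z)<|r|$ then $w$ vanishes on $Z$. Therefore $Z$ maps to $\sigma(B)$, and $\mc$ is trivial on $Z$.
\end{proof}

For a finite place $v\notin\Sigma$ the scheme $\xc_v$ is smooth, so that $L$ extends to a line bundle $\lc$ on it. We take a normal model $\yc$ mapping to $\xc_v\times_{\oc_v}\xc_v$, and $\mc=p_1^*\lc\otimes p_2^*\lc^{-1}$. Again $1$ has norm one. These are the places where the height appears.

\begin{lemma}\label{good}
For a finite place $v\notin\Sigma$ one has
$$
\int\log\tau\;c_1(\overline M)_v^2=-2q\log\frac1{|a|_v}.
$$
\end{lemma}

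\begin{proof}[Proof of Lemma \ref{good}]
Denote by $X_0$ the special fibre of $\xc_v$. Only the components $Z$ with $\mc^2\cdot Z\neq0$ matter. The image of such a $Z$ in $X_0\times X_0$ is a surface different from the diagonal. Scale the coordinates so that $\|y\|_Z=1$. If $|z_1|_Z\leq1$ and $|z_2|_Z\leq1$, it follows that $\tau(Z)=1$, and $Z$ contributes nothing.

Assume $|z_1|_Z>1$. Then $p_1$ contracts $Z$ to the reduction of $P$, and so $p_2$ maps $Z$ onto $X_0$. Hence
$$
|z_2|_Z\leq1,\qquad\tau(Z)=|z_1|_Z,\qquad\mc^2\cdot Z=-q\,[k_v(Z):k_v(X_0)].
$$
The components mapped onto $X_0$ by $p_2$ correspond to the extensions, through $p_2$, of the absolute value of $K(X)$ defined by $X_0$, and $m_Z[k_v(Z):k_v(X_0)]$ is the local degree. Therefore the components with $|z_1|_Z>1$ contribute
$$
-q\sum_\zeta\log^+|\zeta|,
$$
where $\zeta$ runs over the roots of the polynomial $f(y,z)\in K(X)[z]$. (The root $z_2$ adds zero to this sum.) The reduction of this polynomial is not zero, because a smooth surface of degree $d\geq2$ is not a cone. Its leading coefficient is $a$, and so the sum equals $\log(1/|a|_v)$ by Gauss' Lemma. By symmetry, the components with $|z_2|_Z>1$ contribute the same amount.
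\end{proof}

For $v\mid\infty$ we give $L$ a metric whose Chern form $\gamma$ is harmonic for the Fubini-Study form $\omega$ of $X(\bC)$, and we give $M$ the induced metric. Then $1$ has norm one, and $c_1(\overline M)_v=p_1^*\gamma-p_2^*\gamma$.

\begin{lemma}\label{arch}
There is a constant $c_1\geq1$, depending only on $d$, such that for $v\mid\infty$ and $\varepsilon_v=1/(2c_1\mu_v(f))$ one has
$$
\left|\int_{Y(\bC)}\log^+\frac{\varepsilon_v}{\tau}\;c_1(\overline M)_v^2\right|\leq cq .
$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{arch}]
The form $\gamma\wedge\omega$ is harmonic with integral zero, so it vanishes. By the Hodge-Riemann relations, $\int_X|\gamma|^2\omega^2$ is an absolute constant times $q$.

We may integrate over $R$ instead of $Y$, and assume $\|f\|_v=1$. The plane is the union of three closed unit bidiscs, and it suffices to integrate over one of them, say $y_3=1$, $|y_1|,|y_2|\leq1$. There $\tau=|z_1-z_2|$. Let $X'\subset\bC^3$ be the part of $X$ over this bidisc. By Lemma \ref{centre}, $X'$ lies in a ball of radius $c$, where the second derivatives of $f$ are bounded by $c$. By Euler's relation, at every $x\in X'$ the largest of the three first derivatives has modulus at least $1/(c\mu_v(f))$. Put $\delta=2\varepsilon_v$. Choose $c_1$ so large that, on the polydisc of radius $20\delta$ about $x$, each first derivative differs from its value at $x$ by at most one hundredth of that modulus.

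Near $x$ we use coordinates centred at $x$ and divided by $\delta$, for which we keep the names $y_1,y_2,z$. By the Implicit Function Theorem, $X$ contains a graph $G_x$ expressing the coordinate with the largest derivative as a holomorphic function $g$ of the other two. The function $g$ is defined on the bidisc of radius $4$ and satisfies $|g|\leq10$, and all the points of $X$ in the unit polydisc lie on $G_x$.

On the bidisc of radius $3$, the metric $\delta^{-2}\omega$ of $G_x$ is uniformly comparable with the Euclidean one, with uniformly bounded derivatives. Moreover, the $L^2$ norm of a $2$-form on a surface does not change when the metric is rescaled. So the interior elliptic estimate for the harmonic form $\gamma$ shows that its coefficients on the unit bidisc are at most $c\sqrt{q_x}$, where
$$
q_x=\int_{G_x}|\gamma|^2\omega^2 .
$$

Let $x$ run over a maximal set of points of $X'$ at mutual distance at least $\delta/2$, in the maximum norm of the original coordinates. The sets $G_x$ have bounded overlap, so that $\sum_xq_x\leq cq$. Every pair with $\tau<\varepsilon_v$ has both points in the unit polydisc attached to some $x$. Fix this $x$. For $0<t\leq1$, let $R_t\subset R$ be the set of pairs of distinct points of the unit polydisc with $|z_1-z_2|<t$. We claim that, in the rescaled coordinates,
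\begin{equation}\label{volume}
\vol(R_t)\leq c\,t^\alpha
\end{equation}
for some $\alpha>0$ depending only on $d$. This implies the lemma, because the pairs attached to $x$ contribute at most
$$
cq_x\int_{R_1}\log\frac1{|z_1-z_2|}\,d\vol=cq_x\int_0^1\vol(R_t)\,\frac{dt}t\leq cq_x .
$$

If $G_x$ is given by $z=g(y_1,y_2)$, then $R_t$ is empty. So we may assume that it is given by $y_2=g(y_1,z)$. By Wirtinger's formula, $\vol(R_t)$ is at most $c$ times the sum of the volumes of the projections of $R_t$ onto the coordinate planes $(z_1,z_2)$, $(y_1,z_1)$ and $(y_1,z_2)$, counted with multiplicities. By B\'ezout's Theorem the multiplicities are at most $d(d-1)$ almost everywhere. The first projection has volume at most $ct^2$. By symmetry, it remains to estimate the second one.

Fix $y_1$ and put $\varphi(z)=g(y_1,z)-g(y_1,0)$. Since $\partial f/\partial y_2$ is almost constant, on the disc $|z|\leq3$ the function $|\varphi|$ is comparable with the modulus of a constant multiple of $f(y_1,g(y_1,0),z)$. This is a polynomial in $z$ of degree exactly $d$. Hence $\varphi$ is not zero, and
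$$
\max_{|z|\leq3}|\varphi|\leq c\max_{|z|\leq1}|\varphi| .
$$
Scale $\varphi$ so that the maximum on the right is $1$. Then $|\varphi'|$ and $|\varphi''|$ are at most $c$ for $|z|\leq5/2$, while $|\varphi'|\geq1$ at some point of the closed unit disc. By Jensen's formula and Harnack's inequality, $\varphi'$ has at most $c$ zeros $\zeta_i$ in the disc of radius $2$, and
$$
|\varphi'(z)|\geq\frac1c\prod_i|z-\zeta_i|\qquad\text{for }|z|\leq1.
$$
At a point of $R_t$ one has $\varphi(z_1)=\varphi(z_2)$ with $0<|z_1-z_2|<t$, and so $|\varphi'(z_1)|\leq ct$. Therefore $z_1$ lies in a set of area at most $ct^\alpha$. Integrating with respect to $y_1$ we obtain (\ref{volume}).
\end{proof}

We can now finish the proof. The metrics just defined come from a model over $\oc_K$, with smooth metrics at infinity. So $\overline M$ is integrable. Its restriction to $\dv(s)$ is trivial as an adelic line bundle, and hence the first term on the right of (\ref{induction}) vanishes.

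Put $\varepsilon_v=|r_v|_v$ for $v\in\Sigma$, and denote by $\Sigma'$ the union of $\Sigma$ with the archimedean places. For a local section $\xi$ of $A$ define
$$
\|\xi\|_{\overline A,v}=\frac{|\xi|}{\max\{\|y\|,\,|s|/\varepsilon_v\}}\quad\text{if }v\in\Sigma',\qquad
\|\xi\|_{\overline A,v}=\frac{|\xi|}{\|y\|}\quad\text{if }v\notin\Sigma' .
$$
All these metrics are semipositive. The sections $y_1,y_2,y_3$ generate $A$ on $Y$ and have norm at most one at every place. Therefore $\overline A$ is nef. For $v\notin\Sigma'$ we have $\|s\|_{\overline A,v}=\tau$, while for $v\in\Sigma'$
$$
\log\|s\|_{\overline A,v}=\log\varepsilon_v-\log^+(\varepsilon_v/\tau).
$$
By Lemma \ref{bad}, the last term has integral zero when $v\in\Sigma$. So (\ref{square}), (\ref{hodge}), (\ref{induction}) and Lemmas \ref{good} and \ref{arch} give
$$
0\geq\overline M^2\cdot\overline A\geq
2q\sum_{v\notin\Sigma'}n_v\log\frac1{|a|_v}-2dq\sum_{v\in\Sigma'}n_v\log\frac1{\varepsilon_v}-cq .
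$$
Dividing by $2q$ and using (\ref{gain}) we get
$$
h(f)\leq d\sum_{v\in\Sigma'}n_v\log\frac1{\varepsilon_v}+c .
$$
In view of (\ref{rv}) and of the definition of $\varepsilon_v$ at infinity, this is the inequality of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
We apply Theorem \ref{main} with $K=\bQ$ and $S=\{\infty\}$, so that $h(f)=\log\|f\|$. For (i), take $r_p=1$ for all $p$.

For (ii), every line bundle on $X$ extends to the blowing-up of $\xc$ at its non-regular points, which is regular. The ideal of these points contains $N$. Taking $r_p=N$ for all $p$, we obtain the assertion on $\Pic(X)$. Next suppose that $f$ is reducible modulo $p$, and write $f=g_1g_2+pg_3$ with forms $g_i$ of positive degree. The three forms have a common zero in $\Ps^3_{\mathbb F_p}$, and at that point $\xc$ is not regular. So $p$ divides $N$, and the last assertion follows from (\ref{fact}).
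\end{proof}

\begin{remark}\label{sharp}
Take $f_0=4x_0^d+x_1^d+x_2^d+x_3^d$, and let $L$ be the bundle of a line on this surface, over a suitable number field. Composing $f_0$ with elements of $SL_4(\bZ)$ we make the height arbitrarily large, without changing anything at the finite places. So the archimedean terms in Theorem \ref{main} are necessary.

The same surface shows that the coefficient $d$ has the right order. The bundle $L$ extends to the blowing-up of the model of $f_0$ along an ideal containing some integer $r\neq0$. Let $t$ be a large multiple of $r$ and of the resultant of $T^4-1$ and $f_0(T^3,T^2,T,1)$, which is not zero. Let $J$ be the cyclic permutation of the basis vectors, and put
$$
C_t=t^3+t^2J+tJ^2+J^3,\qquad f_t=f_0\circ C_t .
$$
Since $(t-J)C_t=t^4-1$, the matrix $C_t$ is invertible at the primes not dividing $t^4-1$. At the other primes $f_t(1,0,0,0)=f_0(t^3,t^2,t,1)$ is a unit, and the rational map defined by $C_t$ is resolved by blowing up an ideal containing $t^4-1$. Hence $f_t$ is primitive, and Theorem \ref{main} applies to it with $r_v=r(t^4-1)$ at all finite places. As $t^{-3d}f_t$ tends to $f_0$, the archimedean condition numbers stay bounded. So the left side of the inequality is $3d\log t+O(1)$, and the expression in brackets is $4\log t+O(1)$. Therefore $d$ cannot be replaced by a number smaller than $3d/4$.
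\end{remark}

\section{Proof of Theorem \ref{NL} and consequences}

\begin{proof}[Proof of Theorem \ref{NL}]
First we compare the condition number with the discriminant. We claim that
\begin{equation}\label{disc}
\mu_v(f)^2\leq c_v\,\frac{\|f\|_v^D}{|\Delta(f)|_v},
\end{equation}
where $c_v=1$ for $v$ finite and $c_v=c$ for $v\mid\infty$. Write a variable form as
$$
b_0x_0^d+x_0^{d-1}(b_1x_1+b_2x_2+b_3x_3)+\cdots .
$$
The discriminant vanishes on the linear space $\Lambda$ defined by $b_0=\dots=b_3=0$, and it is invariant under the substitutions $x_i\mapsto x_i+t_ix_0$, $1\leq i\leq3$. At a general point of $\Lambda$ the singularity at $(1,0,0,0)$ is a node. So the tangent space to the orbit of these substitutions spans, together with $\Lambda$, the hyperplane $b_0=0$. Hence $\partial\Delta/\partial b_i$ vanishes on $\Lambda$ for $1\leq i\leq3$, which means that
$$
\Delta\in(b_0)+(b_1,b_2,b_3)^2 .
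$$
Any point of $X(\overline K_v)$ can be moved to $(1,0,0,0)$ by a unitary matrix if $v\mid\infty$, and by an integral matrix with unit determinant otherwise. Then $b_0=0$, and $(0,b_1,b_2,b_3)$ is the gradient at the point. This proves (\ref{disc}).

The main step is the following local statement.

\begin{proposition}\label{node}
Assume $d\geq4$ and let $v$ be a simple place. Let $K'$ be a finite extension of $K$, and $w$ a place of $K'$ over $v$. Then every line bundle on $X_{K'}$ extends to a line bundle on $\xc_w$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{node}]
Let $F$ be the completion of the maximal unramified extension of $K_v$, let $\oc$ be its ring of integers, and put $\xc_{\oc}=\xc_v\otimes\oc$. By \cite{PS}, the discriminant of a hypersurface has valuation one if and only if the hypersurface is regular and the singular locus of its special fibre is a single nondegenerate double point. As $p$ is odd, $\xc_{\oc}$ is given \'etale locally at this point by
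$$
u_1u_2=u_3^2-\varpi,
$$
where $\varpi$ is a uniformizer (\cite{SGA7}, Exp. XV). Put $F'=F(\sqrt\varpi)$ and $\oc'=\oc[\sqrt\varpi]$. Blowing up the ideal $(u_1,u_3-\sqrt\varpi)$ we obtain a smooth proper algebraic space $\mathcal V$ over $\oc'$, with generic fibre $X_{F'}$. Its special fibre $V$ is the minimal desingularization of the special fibre $X_0$ of $\xc_{\oc}$. Denote by $E\subset V$ the exceptional curve.

We are going to prove that
\begin{equation}\label{inertia}
\Pic(X_{\overline F})=\Pic(X_F).
\end{equation}
The group $\Pic(X_{\overline F})$ embeds in $\ell$-adic cohomology, on which the Galois group of $F'$ acts trivially by the Picard-Lefschetz formula (\cite{SGA7}, Exp. XV). Since $X$ has points over $F$, invariant classes descend. So it suffices to show that the nontrivial automorphism $\iota$ of $F'/F$ fixes the class of every line bundle $L$ on $X_{F'}$.

Suppose that $L\otimes\iota^*L^{-1}$ is not trivial, and extend it to $\mathcal V$. The automorphism $\iota$ acts on $\mathcal V-E$ and is the identity on its special fibre. Hence the extension is trivial on $V-E$, and its restriction to $V$ is $\oc_V(mE)$ for some integer $m$.

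The absolute ramification index of $\oc'$ is $2e_v<p-1$. So, on the formal completion of $\mathcal V$, the logarithm identifies the sheaf $1+\sqrt\varpi\,\oc_{\mathcal V}$ with $\sqrt\varpi\,\oc_{\mathcal V}\simeq\oc_{\mathcal V}$. By Grothendieck's Existence Theorem (see \cite{Knutson} for algebraic spaces) we get an exact sequence
$$
H^1(\mathcal V,\oc_{\mathcal V})\to\Pic(\mathcal V)\to\Pic(V)\to H^2(\mathcal V,\oc_{\mathcal V}).
$$
One has $H^1(V,\oc_V)=H^1(X_0,\oc_{X_0})=0$. Therefore the first group is zero and the last one is torsion free. It follows that $m\neq0$, and then that $\oc_V(E)$ itself lifts to $\mathcal V$.

Let $\Gamma$ be a divisor on $X_{F'}$ representing this lift. Then $\Gamma^2=-2$ and $\Gamma$ has degree zero, so that $h^0(\Gamma)=0$. Put $p_g=\binom{d-1}3$. By the Riemann-Roch Theorem $\chi(\Gamma)=\chi(\oc_X)-1=p_g$, and so
$$
h^0\bigl(X_{F'},\oc_X(d-4)(-\Gamma)\bigr)=h^2(\Gamma)\geq p_g .
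$$
By semicontinuity, $h^0(V,\oc_V(d-4)(-E))\geq p_g$. But these sections are the forms of degree $d-4\geq0$ vanishing at the node, and they form a space of dimension $p_g-1$. This contradiction proves (\ref{inertia}).

Since $\xc_{\oc}$ is regular, (\ref{inertia}) shows that every line bundle on $X_{\overline F}$ comes from a line bundle on $\xc_{\oc}$. Now let $L$ be a line bundle on $X_{K'}$. It extends to the complement of the node in $\xc_w$, uniquely up to isomorphism because the special fibre is integral. The direct image of this extension on $\xc_w$ becomes invertible after the faithfully flat base change to the ring of integers of $FK'_w$. Hence it is invertible.
\end{proof}

Now suppose that $\Pic(X_{\bC})=\Pic(X_{\overline K})$ is not generated by $\oc_X(1)$. Choose a line bundle which is not a power of $\oc_X(1)$, defined over a finite extension $K'$. Let $S$ be the set of places of $K$ which are archimedean, or of bad reduction and not simple. We apply Theorem \ref{main} over $K'$, with the set of places over $S$. By Proposition \ref{node} we may take $r_w=1$ at all other places. Using (\ref{disc}) we obtain
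$$
h(f)\leq\frac d2\sum_{v\in S}n_v\log\frac{\|f\|_v^D}{|\Delta(f)|_v}+c .
$$
By the product formula, the same sum taken over all places is $Dh(f)$. A place of good reduction contributes zero to it, and a simple place contributes $\log\#k_v/[K:\bQ]$. Therefore
$$
\frac1{[K:\bQ]}\sum_{v\ \mathrm{simple}}\log\#k_v\leq\left(D-\frac2d\right)h(f)+c ,
$$
which proves (i).

As for (ii), dividing $f$ by its content preserves the hypothesis, and so we may assume $h(f)=\log\|f\|$. Every prime $p\geq5$ dividing $\Delta(f)$ exactly once is simple. The primes $2$ and $3$ change the product by a factor at most $6$. So (ii) follows from (i), after enlarging the constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cone}]
On $\Omega-\{0\}$ the ratio $|\Delta(f)|/\|f\|^D$ has a positive lower bound, and $\mu_\infty(f)$ is bounded. A form with squarefree discriminant is primitive, and its threefold $\xc$ is regular by \cite{PS}. Hence, if $\|f\|$ is large enough, $\xc$ is factorial by Corollary \ref{coro} with $N=1$, and $\Pic(X_{\bC})$ is generated by $\oc_X(1)$ by Theorem \ref{NL}. The latter means that $\bC[x_0,\dots,x_3]/(f)$ is a unique factorization domain.
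\end{proof}

Finally we show that hypothesis (\ref{hyp}) can be met in every degree.

\medskip
\begin{corollary}\label{examples}
For every $d\geq4$ there are forms of degree $d$ and of arbitrarily large height, defined over number fields of degree $<D$, which satisfy (\ref{hyp}). They define surfaces of Picard number one over $\bC$.
\end{corollary}

\begin{proof}
By Hilbert's Irreducibility Theorem there are integral forms $f_0,f_1$ such that $\delta(T)=\Delta(f_0+Tf_1)$ is irreducible over $\bQ$ and has degree $D$. Let $\theta$ be a root of $\delta$, and $F=\bQ(\theta)$. Choose a positive integer $m$ divisible by the primes up to $2D$, and by the leading coefficient and the discriminant of $\delta$. Then $\bZ[1/m][T]/(\delta)=\oc_F[1/m]$.

Consider the polynomials $g\in\bZ[T]$ of degree $D-1$ which are congruent to $T^{D-1}$ modulo a fixed high power of $m$, and whose lower coefficients are less than a fixed small multiple of the leading one in absolute value. At the places dividing $m\infty$, their roots $t$ satisfy
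\begin{equation}\label{near}
|t|_v\leq1,\qquad|\delta(t)|_v\geq|\delta(0)|_v/2 .
\end{equation}
The numbers $g(\theta)$ are the points of a translate of a lattice of $F\otimes\bR$ which lie in an open cone. For a prime $\mathfrak p\nmid m$ of $F$, the proportion of them which is divisible by $\mathfrak p^2$ is $(N\mathfrak p)^{-2}$. Moreover, the number of such points in a ball of radius $\rho$ about the origin is $O(\rho^D(N\mathfrak p)^{-2})$ uniformly in $\mathfrak p$, because two of them differ by an element of norm $\gg(N\mathfrak p)^2$ and none of them is zero. So, by the usual sieve, a positive proportion of the numbers $g(\theta)$ generate a squarefree ideal of $\oc_F[1/m]$. The corresponding polynomials have infinitely many distinct roots, whose heights are unbounded by Northcott's Theorem.

Let $t$ be one of these roots, and put $K=\bQ(t)$ and $f=f_0+tf_1$. Consider a finite place $v\nmid m$. If $|t|_v>1$, then $X$ has good reduction at $v$, because $\Delta(f_1)$ is a unit. If $|t|_v\leq1$ and the reduction is bad, then the maximal ideal of $\bZ[T]$ determined by $v$ contains $g$ and $\delta$. By our choice of $g$, it is locally generated by them. Hence the local ring of $\bZ[t]$ at this ideal is a discrete valuation ring, with uniformizer $\delta(t)=\Delta(f)$. Since $e_v<D$ and $p>2D$, the place $v$ is simple.

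By (\ref{near}) and the product formula, the left side of (\ref{hyp}) is therefore at least $Dh(f)-O(1)$. So (\ref{hyp}) holds as soon as the height of $t$ is large enough.
\end{proof}

\end{document}
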